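\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\def\reg{\operatorname{reg}} \def\Sym{\operatorname{Sym}}
\def\Tor{\operatorname{Tor}} \def\Tr{\operatorname{Tr}}
\def\vol{\operatorname{vol}} \def\Proj{\operatorname{Proj}}
\def\PP{{\mathbb P}} \def\CC{{\mathbb C}} \def\QQ{{\mathbb Q}}
\def\OO{{\mathcal O}} \def\II{{\mathcal I}} \def\JJ{{\mathcal J}}
\def\EE{{\mathcal E}} \def\FF{{\mathcal F}} \def\NN{{\mathcal N}}
\def\WW{{\mathcal W}} \def\cQ{{\mathcal Q}} \def\cA{{\mathcal A}}
\def\mm{{\mathfrak m}} \def\qq{{\mathfrak q}}
\def\To{\longrightarrow} \def\sk{\smallskip}

\begin{document}
\title[Regularity of smooth varieties of large degree]{The degree bounds the Castelnuovo-Mumford regularity of smooth varieties of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

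\begin{abstract} We prove that, in each dimension, all but finitely many families of smooth complex projective varieties satisfy $\reg X\le \deg X$. More generally, if $X\subset \PP^r$ is smooth of degree $d$ and $d$ is large in terms of $r$, then the $a$th symbolic power of its ideal has regularity at most $da$ for every $a\ge 1$. \end{abstract}
\maketitle

\section*{Introduction}

Let $X\subset\PP^r$ be a smooth connected complex variety of dimension $n$, codimension $e$ and degree $d$, with homogeneous ideal $I$. Its symbolic power $I^{(a)}$ is the saturation of $I^a$. Since $X$ is cut out by hypersurfaces of degree $d$, the vanishing theorem of Bertram, Ein and Lazarsfeld gives the following linear bound.

\begin{Theorem} \label{BEL} {\rm [BEL]} For all $a\ge1$,
$$\reg(I^{(a)})\le da+(e-1)(d-1).$$ \end{Theorem}

The leading term of such bounds is now well understood ([CHT], [Ko], [CEL]). Herzog, Hoa and Trung [HHT] proved that $\reg(I^{(a)})$ has a linear bound for every homogeneous ideal whose singular locus has dimension at most one, and asked what happens in general. Their question was recently answered in the negative [R]. The constant term of their bound is not explicit. It is this term that decides what the bound says about $I$ itself, and even for smooth varieties one meets the following problems. \sk

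\noindent{\bf Question 1.} Is $\reg(I)\le d$? \sk

\noindent{\bf Question 2.} Is $\reg(I^{(a)})\le da$ for all $a \ge 1$? \sk

Question 1 is a weak form of the conjecture of Eisenbud and Goto [EG] that $\reg(I)\le d-e+1$ for nondegenerate $X$. It is singled out in [Kw1]. The conjecture holds for curves [GLP] and for smooth surfaces [La1], and it holds up to an additive constant for smooth varieties of dimension at most six ([Kw1], [Kw2]). For singular varieties there is not even a polynomial bound in $d$ [MP]. For smooth varieties of any dimension, Mumford [BM] proved $\reg(I)\le (n+1)(d-2)+2$, and Kwak and Park [KP] improved this to $n(d-2)+1$ when $X$ is nondegenerate and $e\ge2$. Beheshti and Eisenbud [BE] observed that their conjecture on the fibers of general projections would give the Eisenbud-Goto bound up to a constant depending on $n$ and $r$. \sk

We shall answer both questions in large degree.

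\begin{Theorem} \label{main} For every $r$ there is a number $d_0$ such that every smooth connected variety $X\subset\PP^r$ of degree $d\ge d_0$ satisfies
$$\reg(I^{(a)})\le da\quad\text{for all } a\ge1.$$
For $a=1$, the number $d_0$ can be chosen to depend only on $\dim X$. \end{Theorem}

Smooth varieties of given dimension and bounded degree, embedded in their linear spans, form finitely many families. So Question 1 has a positive answer outside finitely many families in each dimension. For hypersurfaces the bound is an equality. \sk

We also locate the varieties whose regularity can be close to $d$. For a line $\ell\subset\PP^r$, let $c(\ell)$ be the number of points of $X\setminus\ell$ on a general linear space of codimension $n$ containing $\ell$. If $\ell\not\subset X$, then $d-c(\ell)$ is the length of $X\cap\ell$.

\begin{Theorem} \label{lines} Fix $r$ and $\varepsilon>0$. Let $X\subset\PP^r$ be smooth, connected and nondegenerate, with $e\ge2$ and $d$ sufficiently large. If $c(\ell)\ge\varepsilon d$ for all lines $\ell$, then
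$$\reg(I)\le \Big(1-\frac{\varepsilon}{3r}\Big)d.$$
In particular, $X$ satisfies the Eisenbud-Goto bound. \end{Theorem}

These results fall short of the Eisenbud-Goto conjecture for smooth varieties. We do not compute $d_0$, and if there is a line with $c(\ell)<\varepsilon d$, our bound exceeds the conjectured one by $e-1$. \sk

There are three sections. \sk

In Section 1 we project $X$ onto $\PP^n$. Over a Galois cover of $\PP^n$ it becomes a union of $d$ linear sections, and we imitate the theorems of Conca and Herzog [CH] and of Derksen and Sidman [DS] on products and intersections of $d$ linear ideals. This gives the bound $d$ up to an error supported on the ramification divisor. \sk

In Section 2 we prove two asymptotic vanishing theorems. One of them disposes of this error when the sectional genus is $o(d^2)$. The other bounds the regularity by two nef thresholds. The method combines the cutting procedure of Kawamata and Shokurov (cf. [La2, Section 10.4]) with estimates of B\'ezout type for Segre classes. \sk

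In Section 3 we show that the nef thresholds are controlled by lines, and we prove Theorems \ref{main} and \ref{lines}.

\section{Regularity and ramification}

Unless otherwise stated, $X$ is nondegenerate, $n\ge1$ and $e\ge2$. Let $\II$ be its ideal sheaf, $N$ its normal bundle and $H$ the hyperplane class. Then $\reg(I^{(a)})=\reg(\II^a)$. Tensor products and pullbacks are taken in the derived sense, $H^q$ denotes hypercohomology, and pullbacks are often omitted from the notation. \sk

The bundle $V=N(-1)$ is globally generated. We set
$$R=c_1(V)=K_X+(n+1)H,\qquad \rho=R\cdot H^{n-1}.$$
Thus $\rho=2g-2+2d$, where $g$ is the sectional genus. By [BM], both $\II(d)$ and $\OO_X((d-1)H-R)$ are globally generated. \sk

Let $\widetilde\PP$ be the blow-up of $\PP^r$ along $X$, and $G$ its exceptional divisor. On $G$, the line bundle $\OO(G-H)$ is a subbundle of $V$. Hence the determinant of the quotient,
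$$\Theta=R+H-G,$$
is globally generated on $G$, and $\Theta+H$ is ample on $G$. \sk

Let $\pi:X\to\PP^n$ be a general linear projection. Its ramification divisor belongs to $|R|$. The next lemma is proved by differentiating with respect to the center, an idea taken from [Ma] and [BE].

\begin{Lemma} \label{length} Every fiber of $\pi$ has length at most $(n+1)^n$ at each of its points. \end{Lemma}

\begin{proof} Let $\qq$ be the ideal of a fiber in a local ring $(\OO_{X,z},\mm)$. It is a parameter ideal, so its colength is its multiplicity. If this exceeds $(n+1)^n$, then $\mm^{n+1}$ is not integral over $\qq$. Hence there is an arc $\gamma$ along which $\mm$ has some order $\mu$ and $\qq$ has order at least $\nu=(n+1)\mu+1$.

Suppose that this happens for general $\pi$. There are only countably many $\mu$. So for one of them, the variety of pairs $(\pi,\gamma \bmod \tau^\nu)$ dominates the space of projections, and it has a local holomorphic section. Choose affine coordinates $(y,x)\in\CC^n\times\CC^e$, centered at $\gamma(0)$, in which one of these projections is $y$. For small $n\times e$ matrices $b$ we get jets $\gamma_b$ of $X$, depending holomorphically on $b$, with $\gamma_0=\gamma$ and
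$$y(\gamma_b)-b\,x(\gamma_b)\in\CC^n\subset(\CC[\tau]/\tau^\nu)^n.$$
Let $Q$ be the cokernel of the $n\times n$ matrix $\gamma^*d\pi$ over $\CC[\tau]/\tau^\nu$, and let $Q_0\subset Q$ be the image of $\CC^n$. Differentiating with respect to the entries of $b$ gives $x_j(\gamma)Q_0\subset Q_0$ for all $j$. Since $x_j(\gamma)$ is nilpotent and $\dim Q_0\le n$, its $n$th power kills $Q_0$, hence $Q$. Some $x_j(\gamma)$ has order $\mu$, so $\tau^{n\mu}Q=0$.

On the other hand, $\gamma'$ is $\tau^{\mu-1}$ times a primitive vector, and $d\pi$ maps this vector to a multiple of $\tau^{\nu-\mu}$. So $Q$ has a cyclic summand of length at least $\nu-\mu=n\mu+1$, a contradiction. \end{proof}

\begin{Theorem} \label{ramification} Let $\JJ\subset\OO_{\PP^r}$ be the ideal sheaf of the ramification divisor of $\pi$. There is an integer $C$, depending only on $r$, such that the natural map
$$H^1(\JJ^{\otimes C}\otimes\II(m))\To H^1(\II(m))$$
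is zero for $m\ge d-1$. \end{Theorem}

\begin{proof} Write the coordinate ring of $\PP^r$ as $S=A[x_1,\ldots,x_e]$, where $A$ is that of $\PP^n$. Choose a smooth projective model $p:Y\to\PP^n$ of the Galois closure of $\CC(X)/\CC(\PP^n)$ on which the $d$ conjugate maps $\xi_1,\ldots,\xi_d:Y\to X$ are morphisms. Put
$$A'=\bigoplus_{j\ge0}H^0(Y,jH),\qquad \Omega=\bigoplus_{j\ge0}H^0(Y,K_Y+(n+1+j)H).$$
By the vanishing theorems of Kawamata-Viehweg and Grauert-Riemenschneider, $p_*\omega_Y(n+1)$ is $0$-regular. Hence the $A$-module $\Omega$ and the $S$-module $\Omega[x]$ have regularity $0$. Let $\WW$ be the sheaf of $\Omega[x]$ on $\PP^r$. Pullback and trace of differential forms give maps
$$\iota:\OO_{\PP^r}\To\WW,\qquad \Tr:\WW\To\OO_{\PP^r},$$
whose composite is multiplication by $\deg p$.

Regard $\xi_i$ as a vector in $(A'_1)^e$, and let $I_i\subset A'[x]$ be generated by the entries of $x-\xi_i$. Put $\II'=\bigcap_iI_i\WW$. Then $\iota(\II)\subset\II'$. Also $\Tr(\II')\subset\II$, because the Galois group permutes the $\xi_i$. So $\II$ is a direct summand of $\II'$.

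Let $K_i$ be the Koszul complex of $x-\xi_i$, and $C_i$ its truncation which resolves $I_i$. Let $\NN$ be the sheafification of the complex $\Omega[x]\otimes C_1\otimes\cdots\otimes C_d$, the products being over $A'[x]$. Its term of degree $-j$ is a direct sum of copies of $\WW(-d-j)$. Therefore
$$H^1(\NN(m))=0\quad\text{for } m\ge d-1.$$
Multiplication gives a map $\NN\to\II'$. Let $\EE$ be its cone. It suffices to show that $\JJ^{\otimes C}\otimes\EE\to\EE$ is zero in the derived category. For then $\JJ^{\otimes C}\otimes\II\to\II\to\II'$ lifts to $\NN$.

We examine $\EE$ at a point $z'\in\Proj A'[x]$ above $z\in\PP^r$. Let $\Lambda$ be the set of indices $i$ with $z'\in V(I_i)$. If $z\notin X$, then $\Lambda$ is empty and $\EE$ is exact at $z'$. Let $z\in X$. The characteristic polynomial of a linear form $l(x)$ on the locally free algebra $\pi_*\OO_X$ has the roots $l(\xi_i)$. Taking $l$ general, we see that $|\Lambda|$ is the length at $z$ of the fiber of $\pi$. So $|\Lambda|\le(n+1)^n$ by Lemma \ref{length}.

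We claim that $\JJ\subset I_i+I_j$ at $z'$ for distinct $i,j\in\Lambda$. Let $f=(f_1,\ldots,f_e)$ be polynomials of $I$ which generate $\II$ at $z$. Then $\JJ$ is generated there by $f$ and $\det(\partial f/\partial x)$. We have
$$0=f(\xi_j)-f(\xi_i)=M\cdot(\xi_j-\xi_i)$$
for a matrix $M$ which is congruent to $(\partial f/\partial x)(\xi_i)$ modulo the entries of $\xi_j-\xi_i$. Since $A'$ is a domain and $\xi_i\ne\xi_j$, we get $\det M=0$, which proves the claim.

Now $C_i$ is the shifted cone of $A'[x]\to K_i$. So at $z'$ the complex $\NN$ is an iterated extension of the complexes
$$\WW\otimes\bigotimes_{i\in\Lambda'}K_i[-1],\qquad \Lambda'\subset\Lambda.$$
Those with $|\Lambda'|\le1$ form the quotient $[\WW\to\bigoplus_i\WW/I_i\WW]$, which lies in degrees $0$ and $1$ and has kernel $\II'$. By the claim, $\JJ$ kills the cohomology of all the others. It follows that $\EE$ has a bounded number of cohomology sheaves, each killed by a bounded power of $\JJ$. Thus $\EE$ is an iterated extension of at most $C=C(r)$ shifts of sheaves killed by $\JJ$.

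For such a sheaf $\FF$, the map $\FF\to(\OO/\JJ)\otimes\FF$ splits, so $\JJ\otimes\FF\to\FF$ is zero. By induction on the number of extensions, $\JJ^{\otimes C}\otimes\EE\to\EE$ is zero. \end{proof}

\section{Asymptotic vanishing theorems}

From now on we fix $n$ and $r$ and consider a sequence of varieties $X$ with $d\to\infty$. All auxiliary objects vary along the sequence, or along a subsequence, and auxiliary varieties have bounded dimension. The word ``bounded'' and the symbols $O$ and $o$ refer to the sequence. Assertions are meant to hold for all but finitely many of its members. \sk

The letter $F$ will denote a smooth connected projective variety with a morphism to $\PP^r$. A {\it modification} of $F$ is a smooth projective variety with a birational morphism to $F$. \sk

\noindent{\bf Definition.} A divisor $L$ on $F$ has {\it level} $t$ if $L\equiv B+A+tH$, where $A$ is an ample $\QQ$-divisor and $B$ is a $\QQ$-divisor with simple normal crossings and coefficients in $[0,1)$. \sk

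In this case, the Kawamata-Viehweg theorem gives $H^q(K_F+L+D)=0$ for $q\ge1$ whenever $tH+D$ is nef. Moreover, if $t\ge0$ and $\Phi$ is the pullback of $\OO(1)$ under a morphism $F\to\PP^1$, then
\begin{equation}\label{pencil} H^q(K_F+L-j\Phi)=0\quad\text{for } q\ge2,\ j\ge0. \end{equation}
To see this, restrict $K_F+L$ to the union of $j$ general fibers, which has trivial normal bundle, and apply the same theorem there.

\begin{Lemma} \label{cut} Let $L$ have level $t$ on $F$, and let $\Delta$ be an effective $\QQ$-divisor on a modification $F'$. There are a modification $\mu:\widetilde F\to F$ dominating $F'$ and a divisor $\widetilde L\equiv B+A+tH$ of level $t$ with $R\mu_*\OO(K_{\widetilde F}+\widetilde L)=\OO(K_F+L)$, such that the divisors $D_s=\lfloor B+s\Delta\rfloor$, for rational $0\le s\le1$, have the following properties for every $u\ge0$.\par
{\rm (i)} If $uH-\Delta$ is nef, then $\widetilde L-D_s$ has level $t-u$.\par
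{\rm (ii)} If $uH-\Delta$ is nef on the support of $\Delta$, then $\OO_{D_1}(K_{\widetilde F}+\widetilde L)$ has a filtration with quotients $\OO_Z(K_Z+L_Z)$, where $Z$ is a smooth prime divisor and $L_Z$ has level $t-u$. \end{Lemma}

\begin{proof} Write $L\equiv B_0+A_0+tH$. Take a log resolution $\mu$ of all the data, and write $K_{\widetilde F}+B_1=\mu^*(K_F+B_0)$. Add to $B_1$ a small effective exceptional $\QQ$-divisor whose subtraction makes $\mu^*A_0$ ample. The coefficients of $B_1$ remain less than $1$. Set
$$K_{\widetilde F}+\widetilde L=\mu^*(K_F+L)-\lfloor B_1\rfloor.$$
Then $\widetilde L$ has level $t$ with $B=\{B_1\}$. The formula for $R\mu_*$ follows from relative vanishing, since $-\lfloor B_1\rfloor$ is effective and exceptional.

After a small change of $B$ and $A$, the divisors $D_s$ jump by one prime component at a time. We have
$$\widetilde L-D_s\equiv\{B+s\Delta\}+A+(t-su)H+s(uH-\Delta),$$
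which gives (i). If $Z$ is the component which jumps at $s$, then $Z$ does not occur in $\{B+s\Delta\}$. The corresponding quotient is $\OO_Z(K_Z+\widetilde L-D_s)$, which gives (ii). \end{proof}

\noindent{\bf Definition.} Let a sequence $t\to\infty$ be given. A divisor is {\it admissible} if it has level $t-o(t)$. An effective divisor $E$ is {\it $t$-negligible} if $E\le\Delta$ for a $\QQ$-divisor $\Delta\equiv uH$ with $u=o(t)$.

A complex is {\it $E$-approximated} by a list of complexes if it is an iterated extension of a bounded number of complexes $\cQ$ such that each natural map $\cQ(-E)\to\cQ(E)$ factors through a direct sum of members of the list.

\begin{Proposition} \label{criterion} Let $\FF$ be a perfect complex on $F_0$, and fix $q$. Assume that every $F$ mapping to $F_0$ has a modification $F'$ on which $\FF$ is $E$-approximated, with $E$ $t$-negligible, by complexes $\cQ'$ such that
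$$H^q(\OO(K+L)\otimes\cQ')=0$$
for all admissible $L$ on modifications of $F'$. Then $H^q(\OO(K_F+L)\otimes\FF)=0$ for all $F$ mapping to $F_0$ and all admissible $L$ on $F$. \end{Proposition}

\begin{proof} We use induction on $\dim F$. Let $k$ be the number of complexes $\cQ$, and choose $\Delta_0\ge E$ with $\Delta_0\equiv o(t)H$. Apply Lemma \ref{cut} to $\Delta=2k\Delta_0$, and put
$$L_i=\widetilde L-\lfloor B+i\Delta_0\rfloor,\qquad 0\le i\le2k.$$
These divisors are admissible, and $L_i-L_{i+1}\ge E$. So the map $\cQ(L_{2i+2})\to\cQ(L_{2i})$ factors through a direct sum of complexes $\cQ'(L_{2i+1})$. After twisting by $K$, it induces zero on $H^q$. Using this once for each $\cQ$, we see that
$$H^q(\OO(K+L_{2k})\otimes\FF)\To H^q(\OO(K+L_0)\otimes\FF)$$
is zero. This map is also surjective, by Lemma \ref{cut}(ii) and the induction hypothesis. Its target is the group in question. \end{proof}

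To find negligible divisors we need two estimates. For a cycle class $\alpha$ on $X$, let $\|\alpha\|$ be the least value of $\deg\alpha_1+\deg\alpha_2$ over all effective cycles $\alpha_1,\alpha_2$ whose difference represents $\alpha$. In the next two lemmas, $T\subset\PP^r$ is an arbitrary subvariety of dimension $\tau\ge1$.

\begin{Lemma} \label{bezout} Let $Z\subset X$ be smooth of pure dimension, with normal bundle $N_Z$ in $\PP^r$. Then
$$\|c(N_Z)\cap s(Z\cap T,T)\|=O(\deg Z\deg T).$$ \end{Lemma}

\begin{proof} Embed $W=Z\cap T$ diagonally in $Z\times T$. Since $Z\times T\to T$ is smooth, there is an exact sequence of cones $0\to T_Z\to C_W(Z\times T)\to C_WT\to0$. By [Fu, Example 4.1.6], our class is therefore $c(T_{\PP^r})\cap s(W,Z\times T)$.

Let $E$ be the exceptional divisor of the blow-up of $W$ in $Z\times T$, and let $H_1,H_2$ be the two hyperplane classes. Then $D=H_1+H_2-E$ is base point free. So $s(W,Z\times T)$ is a combination, with bounded coefficients, of the images of the effective cycles $E\cdot D^i\cdot H_1^j$. Their degrees are at most
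$$(H_1+H_2)^{\dim Z+\tau}=O(\deg Z\deg T).\qedhere$$ \end{proof}

Taking $Z=X$ and $T\subset X$, we get $\|c_i(V)\cap\alpha\|=O(d)\|\alpha\|$ for all $i$ and $\alpha$. Hence, for a fixed polynomial $P$ of weight $k\ge1$ in $H,c_1(V),\ldots,c_e(V)$,
\begin{equation}\label{size} \|P\cap\alpha\|=\begin{cases} O(d^k)\|\alpha\| & \text{in general},\\ O(d^{k-1})\|\alpha\| & \text{if $c_1(V)^k$ does not occur in $P$}.\end{cases} \end{equation}

\begin{Lemma} \label{volume} Let $E$ be an effective divisor on a resolution of $T$. Let $D$ be a divisor such that $D-dH$ is base point free and $D-E$ is nef. If
$$D^\tau-(D-E)^\tau=o(d^\tau)\deg T,$$
then $E$ is $d$-negligible. \end{Lemma}

\begin{proof} Let $0<u\le d$ be rational and let $k$ be sufficiently divisible. A general section of $k(D-uH)$ vanishes on no component of $E$. Multiplication by it embeds $H^0(kuH)/H^0(kuH-kE)$ in $H^0(kD)/H^0(kD-kE)$. Hence
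$$u^\tau\deg T-\vol(uH-E)\le D^\tau-(D-E)^\tau.$$
So $uH-E$ is big for some $u=o(d)$. \end{proof}

Below, $T$ will be the image of $F$ in $\PP^r$. We construct divisors on resolutions of $T$ and pull them back to a modification of $F$. If $T$ is a point, we take $E=0$.

\begin{Lemma} \label{approx} On a modification of $F$ there is a $d$-negligible divisor $E$ with the following property.\par
{\rm (i)} If $T\subset X$, a tensor product of a bounded number $k$ of exterior powers of $N^*$ is $E$-approximated by the line bundles $\OO(-jR-iH)$, with $0\le j\le k$ and $i$ bounded.\par
{\rm (ii)} If $T\not\subset X$, the modification maps to $\widetilde\PP$, and the pullback of $\II$ is $E$-approximated by $\OO(-G)$ and the complexes $\OO_G(-jH)[j-1]$, $1\le j<e$. \end{Lemma}

\begin{proof} (i) Let $\widetilde T$ be the zero locus of $e-1$ general sections of $M=\OO(1)$ on the bundle of rank one quotients of $V$ over a resolution of $T$. It is again a resolution of $T$. Let $U$ be the dual of $\ker(V\to M)$. The sections give a map $U\to\OO^{e-1}$, whose determinant defines a divisor $E\in|R-M|$.

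The pushforward of $M^i$ is the part of weight $i$ of $c(V^*)^{-1}\cap[T]$, in which $c_1(V)^i$ has coefficient $1$. So for $i\ge1$, this monomial does not occur in the pushforward of $E^i=(R-M)^i$. By (\ref{size}),
$$(dH)^\tau-(dH-E)^\tau=O(d^{\tau-1})\deg T.$$
Since $dH-E=(dH-R)+M$ is nef, $E$ is $d$-negligible by Lemma \ref{volume}.

Now $\bigwedge^iV^*$ is an extension of $\bigwedge^iU$ by $\bigwedge^{i-1}U\otimes\OO(E-R)$. By Cramer's rule, $\bigwedge^iU\to(\bigwedge^iU)(E)$ factors through a trivial bundle. So a bounded multiple of $E$ has the required property. \sk

(ii) Take a resolution $T'$ of $T$ which maps to $\widetilde\PP$, and write $G$ also for the pullback divisor. On the scheme $G$, let $U$ be the dual of $V/\OO(G-H)$. Locally, the pullback of $\OO_X$ is the Koszul complex of $(g,0,\ldots,0)$, where $g$ is an equation of $G$. Its cohomology in degree $-j$ is the $j$th exterior power of the excess conormal bundle $U(-1)$. Hence the pullback of $\II$ is an iterated extension of $\OO(-G)$ and the complexes
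$$(\textstyle\bigwedge^jU)(-j)[j-1],\qquad 1\le j<e.$$

Choose $e-1$ general sections of $V$. They give a map $U\to\OO_G^{e-1}$ whose determinant $\sigma\in H^0(G,\Theta)$ is a non-zerodivisor. Blow up the ideal $(g,\sigma)$ of $T'$ and resolve, so that this ideal becomes $\OO(-E)$. Write $G=E+G'$, with local equations $g=hh'$. Then $\sigma=vh$, where $v$ is well defined and invertible modulo $h'$. In particular, $E|_{G'}=\Theta|_{G'}$. Moreover, $v^{-1}h$ defines a map $\OO_G(\Theta)\to\OO_G(2E)$ which sends $\sigma$ to $h^2$. By Cramer's rule, $\bigwedge^jU\to(\bigwedge^jU)(2E)$ factors through a trivial bundle on $G$.

It remains to show that $E$ is $d$-negligible. Put $D=3dH-G$. Then $D-E=(3dH-2G)+G'$, and on $G'$ it equals $(3d-1)H-R$. So it is nef. The center of the blow-up is a local complete intersection, whence
$$D^\tau-(D-E)^\tau=\int_{T'}\frac{(1+D)^\tau\, G\,\Theta}{(1+G)(1+\Theta)}.$$
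We claim that the pushforward of $G^{i+1}\Theta$ to $X$ has norm $O(d^{i+1})\deg T$. By (\ref{size}), the integral is then $O(d^{\tau-1})\deg T$, and Lemma \ref{volume} applies.

The pushforward of $G/(1+G)$ is $s=s(X\cap T,T)$. By Lemma \ref{bezout}, $s=c(N)^{-1}\cap\alpha$, where $\|\alpha\|=O(d)\deg T$ and $\dim\alpha\le\tau-1$. So the pushforward of $G^{i+1}H$ has the required norm. That of $G^{i+1}(R-G)$ is, up to sign, the part of dimension $\tau-i-2$ of
$$(1+R)\,c(N)^{-1}\cap\alpha.$$
Only terms of weight $k\le i+1$ of $(1+R)c(N)^{-1}$ contribute, and for $k\ge1$ they do not contain $c_1(V)^k$. So the claim follows from (\ref{size}). \end{proof}

\begin{Theorem} \label{nef} Let $0<\theta<\theta'$ be fixed. If $\theta dH-R$ is nef on $X$ and $\theta dH-G$ is nef on $\widetilde\PP$, then $\reg(\II)\le\theta'd$. \end{Theorem}

\begin{proof} Let $1\le q\le r$ and $t=\theta'd$. We apply Proposition \ref{criterion} to $\II$ on $\PP^r$. If $T\subset X$, the pullback of $\II$ has cohomology $\bigwedge^jN^*$ in degree $1-j$, for $j\ge1$, and we use Lemma \ref{approx}(i) with $k=1$. If $T\not\subset X$, we use Lemma \ref{approx}(ii).

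For admissible $L$ and bounded $i$, the divisors
$$K+L-iH,\qquad K+L-iH-R,\qquad K+L-iH-G$$
have no higher cohomology. Hence $\OO_G(K+L-iH)$ has none either, and the hypothesis of the proposition holds. For $m=\lfloor\theta'd\rfloor-q$, the divisor $mH-K_{\PP^r}$ is admissible. So $H^q(\II(m))=0$. \end{proof}

The second theorem says that if the sectional genus is small, then $R$ and $G$ behave like the pencil in (\ref{pencil}).

\begin{Theorem} \label{small} Assume that $\rho=o(d^2)$. Fix $\theta>0$. Let $j\ge1$, not necessarily bounded, and let $L$ have level $t\ge\theta jd$ on $F$. Then for $q\ge2$,\par
{\rm (i)} $H^q(K_F+L-jR)=0$ if $F$ maps to $X$,\par
{\rm (ii)} $H^q(K_F+L-jG)=0$ if $F$ maps to $\widetilde\PP$. \end{Theorem}

\begin{proof} We use Proposition \ref{criterion}. Note that $jE$ is $t$-negligible if $E$ is $d$-negligible. Given $T$, let $Z\in|R|$ be a general member. It is smooth of degree $\rho$. \sk

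(i) Here $c(N_Z)\cap s(Z\cap T,T)=c(N)R\cap[T]$. So if $\tau\ge2$, Lemma \ref{bezout} gives $R^2H^{\tau-2}\cdot T=O(\rho)\deg T$. On a resolution of $T$, blow up the intersection of two general members of $|R|$. We get $R=E+\Phi$, where $\Phi$ is as in (\ref{pencil}) and $E=0$ if $\tau\le1$. The divisor $dH-E$ is nef. Since $R$ and $dH-R$ are nef,
$$(dH)^\tau-(dH-E)^\tau=\int_T\frac{(1+dH)^\tau R^2}{(1+R)^2}=O(d^{\tau-2}\rho)\deg T.$$
Thus $E$ is $d$-negligible. Now $\OO(-jR)$ is $jE$-approximated by $\OO(-j\Phi)$, and (\ref{pencil}) gives the required vanishing. \sk

(ii) If $F$ maps into $G$, then $-jG=j\Theta-jH-jR$, and the vanishing follows from (i). Otherwise $T\not\subset X$, and $Z\cap T$ has codimension at least two in $T$. Take a resolution of $T$ on which the ideals of $X$ and $Z$ become $\OO(-G)$ and $\OO(-E)$. Write $G=E+G'$. The ideal $\OO_X(-R)$ of $Z$ in $X$ maps onto $\OO(-E)/\OO(-G)$, so $E|_{G'}=R|_{G'}$. It follows that $dH-E=(dH-G)+G'$ is nef.

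By Lemma \ref{bezout}, $s(Z\cap T,T)=c(N)^{-1}(1+R)^{-1}\cap\alpha$ with $\|\alpha\|=O(\rho)\deg T$ and $\dim\alpha\le\tau-2$. Hence (\ref{size}) gives
$$(dH)^\tau-(dH-E)^\tau=O(d^{\tau-2}\rho)\deg T,$$
and $E$ is $d$-negligible.

The bundle $\OO(-jG)$ is $jE$-approximated by $\OO(-jG')$. On $G'$ we have $H-G'=\Theta$, which is nef. So for admissible $L$, Lemma \ref{cut}(ii) with $\Delta=jG'$ and $u=j$ shows that $\OO_{jG'}(K+L)$ has no higher cohomology. Therefore $H^q(K+L-jG')=0$ for $q\ge2$, as required. \end{proof}

\section{Linear bounds for symbolic powers}

We first relate the nef thresholds of Theorem \ref{nef} to lines. The argument is a slope inequality in the spirit of [CoH]. Note that $c(\ell)=D^n$, where $D$ is the divisor on the blow-up of $X$ along $X\cap\ell$ which defines the projection from $\ell$.

\begin{Lemma} \label{slope} Assume that $c(\ell)\ge c$ for all lines $\ell$, and put $s=d-c/2r$. Then $sH-R$ and $(s+1)H-G$ are nef. \end{Lemma}

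\begin{proof} Let $\gamma:\Gamma\to\PP^r$ be a morphism of degree $h>0$ from a smooth projective curve. Put $v=R\cdot\Gamma$ if $\gamma(\Gamma)\subset X$, and $v=G\cdot\Gamma$ otherwise. Since $\Theta$ is nef on $G$, it suffices to show that $v\le sh$.

Let $Q=\gamma^*T_{\PP^r}(-1)$, a globally generated bundle of rank $r$ and degree $h$. On the bundle of lines $\PP(Q)$, let $\zeta$ be the class of $\OO(1)$ and $\Phi$ the class of a fiber. Since $\zeta^r=-h$, the class $\zeta+(h/2r)\Phi$ is not nef. So after replacing $\Gamma$ by a finite cover, $Q$ has a line subbundle of degree $\mu\ge h/2r$. This subbundle defines a family of lines $\ell$ through the points of $\gamma(\Gamma)$. Let $Q'$ be the quotient bundle, of degree $h-\mu$.

Projection from the points and from the lines gives rational maps from $X\times\Gamma$ to $\PP(Q)$ and $\PP(Q')$. Resolve both, and let $\zeta$ and $\zeta'=\zeta-E$ be the pullbacks of the tautological classes. The divisor $E$ is effective, and $\zeta\equiv-\mu\Phi$ on $E$. The base scheme of the first map is either the curvilinear scheme $\gamma^{-1}(X)$, or the graph of $\gamma$, with normal bundle $\gamma^*T_X$. In both cases $\zeta^{n+1}=-v$. Put
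$$c'=\zeta'^{\,n}\Phi,\qquad k=E\,\zeta'^{\,n-1}\Phi.$$
Then $c'\ge c$ and $c'+k=\zeta^n\Phi\le d$.

The Chern classes $\zeta'^{\,i}+(h-\mu)\Phi\,\zeta'^{\,i-1}$ of the globally generated bundle $Q'/\OO(-\zeta')$ are nonnegative on effective cycles. Hence $\zeta'^{\,n+1}\ge-(h-\mu)c'$ and $E\,\zeta'^{\,n}\ge-(h-\mu)k$. It follows that
$$-v=\zeta'^{\,n+1}+E\,\zeta'^{\,n}-\mu k\ \ge\ -h(c'+k)+\mu c'\ \ge\ -sh.\qedhere$$ \end{proof}

\begin{proof}[Proof of Theorem \ref{lines}] If the assertion fails, there is a sequence of counterexamples with $n$ fixed and $d\to\infty$. By Lemma \ref{slope}, Theorem \ref{nef} applies to it with $\theta=1-2\varepsilon/5r$ and $\theta'=1-\varepsilon/3r$, a contradiction. \end{proof}

A line with small $c(\ell)$ forces the sectional genus to be small, except for the following varieties ([Il], [KP, Section 2.3]). \sk

\noindent{\bf Definition.} Let $\cA$ be an ample bundle of rank $n-1$ and degree $y$ on $\PP^1$. Let $Y$ be the bundle of rank one quotients of $\OO^2\oplus\cA$, with tautological class $H$ and fiber class $\Phi$. A {\it Roth variety} is a smooth member of $|bH+\Phi|$, $b\ge1$, embedded by a subspace of $H^0(Y,H)$. \sk

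For a Roth variety, $d=by+1$ and $R=bH+(y-1)\Phi$, so $\rho\le(b+1)d$. We shall use the following theorem of Noma [No, Corollary 6.2] (see also [KP, Section 2.5]). Let $n\ge2$, and suppose that for infinitely many $u\in X$, the line through $u$ and a general point of $X$ meets $X$ in length at least three. Then $X$ is a Roth variety.

\begin{Lemma} \label{genus} For every line $\ell$, either $\rho\le(2c(\ell)+4)d$ or $X$ is a Roth variety. \end{Lemma}

\begin{proof} Put $c=c(\ell)$. A curve of degree at most $d$ whose normalization has a map of degree $c$ to $\PP^1$ has geometric genus at most $cd$, as one sees by mapping it birationally into $\PP^1\times\PP^1$.

If $\ell\not\subset X$, then $X\cap\ell$ is curvilinear. So $n-1$ general hyperplanes through $\ell$ cut out a smooth connected curve on $X$. It is not a plane curve, since $e\ge2$. Thus $c>0$ and $\rho\le2cd+2d$.

If $\ell\subset X$, blow it up, and let $C$ be the smooth curve cut out by $n-1$ general members of the system $D$ of hyperplanes through $\ell$. By adjunction,
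$$\deg K_C=(R-3H+D)D^{n-1}=\rho-R\cdot\ell-3(d-1)+c\ \ge\ \rho-4d.$$
If $c>0$, then $C$ is irreducible, $\deg K_C\le2cd$, and we are done. If $c=0$, then $C$ consists of general fibers of the projection from $\ell$, and these lie in planes through $\ell$. If also $\rho>4d$, they have degree at least four. Then Noma's theorem applies to the points $u\in\ell$. \end{proof}

\begin{Lemma} \label{roth} For a sequence of Roth varieties with $y$ bounded, we have $y\ge2$ and $H^1(\II(d-1))=0$. \end{Lemma}

\begin{proof} Let $z=(z_0,z_1)$ be a basis of sections of $\OO^2$, and put $m=d-1=by$. Then
$$H^0(Y,mH)=\bigoplus_{i=0}^mH^0(\Sym^i\cA)\otimes\CC[z]_{m-i}.$$
This space maps onto $H^0(\OO_X(m))$, because $H^1(Y,(m-b)H-\Phi)=0$.

Let $f$ be the equation of $X$. Its component with $i=0$ is $f_0=t_0g_0+t_1g_1$, where $t_0,t_1$ are coordinates on $\PP^1$ and $g_0,g_1\in\CC[z]_b$. These forms are coprime, since $X$ contains no curve contracted by $H$. So $X$ contains a line $\ell$ with coordinates $z$, which projects to $\PP^1$ by a map $g$ of degree $b$. Its conormal bundle in $X$ is $(g^*\cA)(-1)$.

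After changing the splitting of $\OO^2\oplus\cA$, the space of linear forms on $\PP^r$ is $\CC[z]_1\oplus U$ with $U\subset H^0(\cA)$. As $U$ generates the ideal of $\ell$, it generates $\cA$. The kernel $M$ of $U\otimes\OO\to\cA$ has rank $e\ge2$, degree $-y$ and no sections. Hence $y\ge2$, and the summands of $M$ have degree at least $1-y$.

We claim that $U$ embeds the scroll $Y_0$ of rank one quotients of $\cA$. Otherwise it contracts a subscheme $\eta$ of length two. Since $U$ embeds the fibers, $\eta$ embeds in $\PP^1$. Choose $u\in U$ which generates $\OO_\eta(1)$. The preimage of $\eta$ under the projection $Y\dashrightarrow Y_0$ is ${\mathbb A}^2\times\eta$, with coordinates $z_0/u,z_1/u$. Its map to $\PP^r$ factors through ${\mathbb A}^2$. On it, $f=t_0p_0+t_1p_1$ for polynomials $p_0,p_1$ on ${\mathbb A}^2$ with leading forms $g_0,g_1$. By B\'ezout's theorem they have a common zero $w$. Then $\{w\}\times\eta\subset X$ is contracted, which is impossible.

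By Mumford's bound for $Y_0$, the map $\Sym^iU\to H^0(\Sym^i\cA)$ is onto for $i\ge ny$. Let $i<ny$. Modulo multiples of $f_0$, the $i$th summand above embeds in $H^0(\ell,(g^*\Sym^i\cA)(m-i))$. The space $\Sym^iU\otimes\CC[z]_{m-i}$ maps onto this group. Indeed, the kernel of the corresponding map of bundles is a quotient of $(g^*M)(m-i)\otimes\Sym^{i-1}U$, whose summands have degree at least $b-i\ge0$.

By descending induction on $i$, every section of $mH$ is a polynomial in $z$ and $U$ modulo $f$. \end{proof}

To pass to powers we need one standard fact. Since $\II$ is locally generated by a regular sequence, its powers have local resolutions which are linear in that sequence. So the maps $\Tor_j(\II^a,\OO_X)\to\Tor_j(\II^{a-1},\OO_X)$ vanish, and $\Tor_j(\II^a,\OO_X)$ is the image of the Koszul differential
$$\textstyle\bigwedge^{j+1}N^*\otimes\Sym^{a-1}N^*\To\bigwedge^jN^*\otimes\Sym^aN^*.$$
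In characteristic zero this image is a direct summand of the source. We obtain a triangle
\begin{equation}\label{triangle} {\mathcal K}_a\To\II^a\otimes\II\To\II^{a+1}, \end{equation}
where ${\mathcal K}_a$ lies in degrees $\le0$, and its cohomology sheaves are direct summands of bundles $\bigwedge^iN^*\otimes\Sym^{a-1}N^*$.

\begin{proof}[Proof of Theorem \ref{main}] The assertion is clear for hypersurfaces. If $X$ is degenerate, let $\II_0$ be its ideal sheaf in its linear span. Filter $\II^a$ by the powers of the ideal of that span. The quotients are sums of sheaves $\II_0^{a-i}(-i)$ with $i<a$, and the last term is $a$-regular. So we may assume that $X$ is nondegenerate and $e\ge2$.

Suppose that the first assertion fails. Then there is a sequence of counterexamples with $n$ and $r$ fixed and $d\to\infty$. By Lemma \ref{genus}, after passing to a subsequence one of the following holds, for some fixed $\varepsilon>0$: \sk

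(A) $\rho=o(d^2)$;\par
(B) $c(\ell)\ge\varepsilon d$ for all lines $\ell$;\par
(C) $X$ is a Roth variety with $b\ge\varepsilon d$, so that $y$ is bounded. \sk

\noindent In each case there is a constant $\theta<1$ with the following property: \sk

$(*)$ If $F$ maps to $X$, $j\ge1$ and $L$ has level at least $\theta jd$, then $H^q(K_F+L-jR)=0$ for $q\ge2$. \sk

\noindent In case (A), every $\theta>0$ will do by Theorem \ref{small}(i). In case (B) we use Lemma \ref{slope}. In case (C) we use (\ref{pencil}), the formula $R=bH+(y-1)\Phi$ and the inequality $b<d/2$.

We record a way of applying $(*)$. Let $i,j\ge0$ be bounded and let $k\ge0$ be arbitrary. Let $F$ be the fiber product over $X$ of $i+1$ copies of $G$. The tautological class of each factor is $\Theta-R-H$, and its relative canonical class is $-e\Theta+(e-1)R$. Since $\Theta+H$ is ample on $G$, we get
\begin{equation}\label{bundle} H^q\big(X,(N^*)^{\otimes i}\otimes\Sym^kN^*(mH-jR)\big)=H^q(F,K_F+L-j'R), \end{equation}
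where $1\le j'=k+O(1)$ and $L$ has level $m-O(k+1)$. \sk

{\it The first power.} Since $(d-n-2)H-K_X$ is nef, Kodaira vanishing gives $H^q(\II(d-q))=0$ for $q\ge2$. We have to show that $H^1(\II(d-1))=0$. In cases (B) and (C) this follows from Theorem \ref{lines} and Lemma \ref{roth}.

Consider case (A). Call a complex $\FF$ on $\PP^r$ {\it good} if $H^q(\FF(d-1))=0$ for all $q\ge2$. This property is preserved by extensions, by direct summands and by the shift $[1]$. By (\ref{bundle}) and $(*)$ with small $\theta$, the sheaves $(N^*)^{\otimes i}(-jR)$ are good for bounded $i,j$. For bounded $a$ we have
$$H^q(\II^a(d-1))=H^q\big(\widetilde\PP,K_{\widetilde\PP}+(d+r)H-(a+e-1)G\big),$$
so $\II^a$ is good by Theorem \ref{small}(ii).

The restrictions of $\II$ and $\OO_X$ to $X$ lie in degrees $\le0$, and their cohomology sheaves are exterior powers of $N^*$. Using (\ref{triangle}), we conclude that every tensor product of a bounded number of copies of $\II$ and $\OO_X(-R)$ is good.

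Now choose $n+1$ general projections onto $\PP^n$. Their ramification divisors have no common point. Let $\JJ_0,\ldots,\JJ_n$ be the ideal sheaves of these divisors in $\PP^r$, and put $\FF_i=\JJ_i^{\otimes C}$, with $C$ as in Theorem \ref{ramification}. Since $\JJ_i/\II\cong\OO_X(-R)$, all complexes $\FF_{i_1}\otimes\cdots\otimes\FF_{i_p}\otimes\II$ are good.

The cones of the maps $\FF_i\to\OO$ have no common point of support, so their tensor product is zero. Therefore $\II$ is the total complex of the Koszul complex
$$\cdots\To\bigoplus_{i<j}\FF_i\otimes\FF_j\otimes\II\To\bigoplus_i\FF_i\otimes\II.$$
The term with $p$ factors $\FF_i$ contributes to $H^1$ through its $H^p$, which vanishes in degree $d-1$ for $p\ge2$. Hence the map
$$\bigoplus_iH^1(\FF_i\otimes\II(d-1))\To H^1(\II(d-1))$$
is surjective. By Theorem \ref{ramification} it is zero. Thus $\II$ is $d$-regular in all three cases. \sk

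{\it Higher powers.} For each $X$ of the sequence, choose $a\ge1$ such that $\II^a$ is $ad$-regular but $\II^{a+1}$ is not $(a+1)d$-regular. We may assume that $a$ is bounded or tends to infinity. Resolving $\II$ by sums of the sheaves $\OO(-d-i)$, we see that
$$H^q\big(\II^a\otimes\II((a+1)d-q)\big)=0\quad\text{for } q\ge1.$$
By (\ref{triangle}), we reach a contradiction if we show that
$$H^q\big(X,\textstyle\bigwedge^iN^*\otimes\Sym^{a-1}N^*(m)\big)=0$$
for $q\ge2$ and $(a+1)d-r\le m\le(a+1)d$.

If $a\to\infty$, this follows from (\ref{bundle}) and $(*)$, because the level of $L$ divided by $j'd$ tends to $1$.

If $a$ is bounded, the bundle $\bigwedge^iN^*\otimes\Sym^{a-1}N^*$ is a direct summand of a tensor product $\FF$ of $a$ exterior powers of $N^*$. Write $mH=K_X+(m+n+1)H-R$, and apply Proposition \ref{criterion} to $\FF(-R)$ on $X$ with $t=(a+1)d$. By Lemma \ref{approx}(i), this bundle is approximated by the line bundles $\OO(-jR-kH)$, with $1\le j\le a+1$ and $k$ bounded. They satisfy the hypothesis of the proposition by $(*)$. This proves the first assertion. \sk

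Finally, a variety of dimension $n$ projects isomorphically into $\PP^{2n+1}$. This changes neither the degree nor the cohomology of $\OO_X(m)$, and $H^1(\II(m))$ is a quotient of the corresponding group for the projection. So for $a=1$, the number $d_0$ obtained for $r=2n+1$ works for all $r$. \end{proof}

The next example shows that the bound is close to sharp in every dimension, also in codimension greater than one. \sk

\noindent{\bf Example.} Let $X\subset\PP^1\times\PP^n\subset\PP^{2n+1}$ be a smooth divisor of type $(k,1)$. Then $d=k+n$, and a general line $\PP^1\times\{p\}$ meets $X$ in $k$ points. So $\II^a(m)$ is not globally generated for $m<ka$. For large $k$ and all $a\ge1$ we get
$$(d-n)a\le\reg(I^{(a)})\le da.$$

\section*{References}

\noindent [BM] D. Bayer and D. Mumford, What can be computed in algebraic geometry?, in: Computational algebraic geometry and commutative algebra (Cortona, 1991), Cambridge Univ. Press, 1993, 1--48.\par

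\noindent [BE] R. Beheshti and D. Eisenbud, Fibers of generic projections, Compos. Math. 146 (2010), 435--456.\par

\noindent [BEL] A. Bertram, L. Ein and R. Lazarsfeld, Vanishing theorems, a theorem of Severi, and the equations defining projective varieties, J. Amer. Math. Soc. 4 (1991), 587--602.\par

\noindent [CH] A. Conca and J. Herzog, Castelnuovo-Mumford regularity of products of ideals, Collect. Math. 54 (2003), 137--152.\par

\noindent [CoH] M. Cornalba and J. Harris, Divisor classes associated to families of stable varieties, with applications to the moduli space of curves, Ann. Sci. \'Ecole Norm. Sup. 21 (1988), 455--475.\par

\noindent [CEL] S. D. Cutkosky, L. Ein and R. Lazarsfeld, Positivity and complexity of ideal sheaves, Math. Ann. 321 (2001), 213--234.\par

\noindent [CHT] S. D. Cutkosky, J. Herzog and N. V. Trung, Asymptotic behaviour of the Castelnuovo-Mumford regularity, Compositio Math. 118 (1999), 243--261.\par

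\noindent [EG] D. Eisenbud and S. Goto, Linear free resolutions and minimal multiplicity, J. Algebra 88 (1984), 89--133.\par

\noindent [Fu] W. Fulton, Intersection theory, 2nd ed., Springer, 1998.\par

\noindent [GLP] L. Gruson, R. Lazarsfeld and C. Peskine, On a theorem of Castelnuovo, and the equations defining space curves, Invent. Math. 72 (1983), 491--506.\par

\noindent [HHT] J. Herzog, L. T. Hoa and N. V. Trung, Asymptotic linear bounds for the Castelnuovo-Mumford regularity, Trans. Amer. Math. Soc. 354 (2002), 1793--1809.\par

\noindent [Il] B. Ilic, Geometric properties of the double-point divisor, Trans. Amer. Math. Soc. 350 (1998), 1643--1661.\par

\noindent [Ko] V. Kodiyalam, Asymptotic behaviour of Castelnuovo-Mumford regularity, Proc. Amer. Math. Soc. 128 (2000), 407--411.\par

\noindent [Kw1] S. Kwak, Castelnuovo regularity for smooth subvarieties of dimensions 3 and 4, J. Algebraic Geom. 7 (1998), 195--206; arXiv:math/9802013.\par

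\noindent [Kw2] S. Kwak, Generic projections, the equations defining projective varieties and Castelnuovo regularity, Math. Z. 234 (2000), 413--434.\par

\noindent [KP] S. Kwak and J. Park, A bound for Castelnuovo-Mumford regularity by double point divisors, Adv. Math. 364 (2020), 107008; arXiv:1406.7404.\par

\noindent [La1] R. Lazarsfeld, A sharp Castelnuovo bound for smooth surfaces, Duke Math. J. 55 (1987), 423--429.\par

\noindent [La2] R. Lazarsfeld, Positivity in algebraic geometry I, II, Springer, 2004.\par

\noindent [Ma] J. Mather, Generic projections, Ann. of Math. 98 (1973), 226--245.\par

\noindent [MP] J. McCullough and I. Peeva, Counterexamples to the Eisenbud-Goto regularity conjecture, J. Amer. Math. Soc. 31 (2018), 473--496.\par

\noindent [No] A. Noma, Generic inner projections of projective varieties and an application to the positivity of double point divisors, Trans. Amer. Math. Soc. 366 (2014), 4603--4623.\par

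\noindent [R] The regularity function of symbolic powers of homogeneous ideals, preprint, 2026, arXiv:2612.09107.\par

\end{document}
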